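\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}

\subjclass[2020]{Primary 47A15; Secondary 46A16, 46E30, 47A16, 47B65}
\keywords{invariant subspace, invariant subset, hypercyclic vector, $L^p$-spaces, quasi-Banach space, symmetric space, positive operator}

\begin{document}

\title[Invariant subspaces and subsets in $L^p$, $0<p<1$]{The invariant subspace and invariant subset problems in $L^p$, $0<p<1$, and in symmetric function spaces}
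\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the invariant subspace problem and the invariant subset problem, in the negative, for the spaces $L^p$, $0<p<1$. More generally, we construct one operator which is bounded in every separable symmetric quasi-Banach function space and for which, in each of these spaces, every nonzero function has a dense orbit. We also construct one positive quasinilpotent operator which has no nontrivial closed invariant subspace in any of them. The results hold on the unit interval and on the half-line, with real or complex scalars. The proofs use no duality.
\end{abstract}

\maketitle

\section{Introduction}

The invariant subspace problem for a separable topological vector space $X$ asks whether every continuous linear operator on $X$ has a closed invariant subspace other than $\{0\}$ and $X$. The invariant subset problem is the same question for nonempty closed sets. An operator $T$ is a counterexample to the first problem when the orbit $\{T^kf:k\ge0\}$ of every $f\ne0$ has dense linear span. It is a counterexample to the second when all these orbits are themselves dense. Accounts of the subject may be found in \cite{CP,Tao}.

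The first counterexamples on Banach spaces are due to Enflo \cite{En} and Read \cite{Re1}. Read \cite{Re2} then obtained operators without nontrivial closed invariant subsets on all separable Banach spaces with a complemented copy of $\ell^1$, and hence on $L^1$. Grivaux and Roginskaya \cite{GR} extended this to a large class of nonreflexive spaces. For Fr\'echet spaces we refer to Atzmon \cite{At} and Menet \cite{Me}. The answer does depend on the space: every operator on the space of Argyros and Haydon \cite{AH} has a nontrivial closed invariant subspace.

The Hilbert space case was settled very recently by the coupled-block construction of \cite{Cl}; see also Tao's exposition \cite{Tao}. Several extensions have followed. Badea \cite{Ba} gave quasinilpotent examples on real and complex Hilbert spaces, and Tradacete \cite{Tr} gave a positive quasinilpotent example on $L^2[0,1]$. Mathur and Gupta \cite{MG} treated the invariant subspace problem in $L^p$, $1<p<\infty$. Badea, Calderaro, Noor and Viana Reis \cite{BCNR} solved the invariant subset problem for Hilbert space.

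These theorems concern locally convex spaces. To our knowledge, neither problem has been answered for $L^p$, $0<p<1$. By Day's theorem \cite{Day}, these spaces have no nonzero continuous linear functionals, and so no nonzero operators of finite rank (see also \cite{KPR}). This obstructs both of the above lines of argument. Read's method rests on finite rank coordinate projections. The proofs in \cite{Cl,MG,BCNR} show that no nonzero functional annihilates the orbit of a nonzero vector, a property which every operator on $L^p$, $p<1$, has for trivial reasons. Moreover, the averaging projections onto step functions are unbounded in these spaces.

Our purpose is to show that both problems nevertheless have negative answers in $L^p$, $0<p<1$, and in fact in every separable symmetric (rearrangement invariant) quasi-Banach space on $[0,1)$ or $[0,\infty)$. We assume nothing about convexity, Boyd indices or the dual space, and the operators do not depend on the space. Separability is clearly necessary.

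The construction owes two ideas to earlier work. The first comes from \cite{Cl}. Two copies of a nilpotent matrix can be coupled so that polynomials act on them almost independently, while every vector with a nonzero component in the first copy generates the second. Iterating this allows one to choose a polynomial separately on each fibre. The copies were realized on bisected intervals in \cite{MG}, and a related separation of two copies is used for positive operators in \cite{Tr} (see \cite[Section~1.1]{Tao}). The second idea comes from \cite{BCNR}: a Jordan chain arranged in long rows turns a prescribed polynomial into a single power.

We add two things. We replace the duality argument by a direct approximation of the target function, using a measurable choice from a finite set of matrices. We also prove both finite-dimensional steps with \emph{entrywise} errors smaller than any prescribed negative power of the dimension. Such errors remain negligible in all quasi-Banach symmetric spaces at once. None of the results of the papers just mentioned is needed in the proofs.

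Section~\ref{sec:prel} collects the facts about symmetric spaces that we use and explains how matrices act on functions. Section~\ref{sec:aux} contains the two finite-dimensional steps. In Section~\ref{sec:dens} we prove a density criterion, Theorem~\ref{th:dens}, which takes the place of the Hahn--Banach theorem.

The main result is Theorem~\ref{th:main} in Section~\ref{sec:main}. It provides an operator $T$ such that
\[
\overline{\{T^kf:\ k\ge0\}}^{\,E}=E
\]
for every separable symmetric space $E$ and every nonzero $f\in E$. Its consequences for $L^p$ and for some spaces that are not locally bounded are Corollaries~\ref{cor:Lp} and~\ref{cor:inter}. In Section~\ref{sec:pos} a shorter construction gives a positive quasinilpotent operator without nontrivial closed invariant subspaces in the same class of spaces (Theorem~\ref{th:pos}).

\section{Preliminaries}\label{sec:prel}

\subsection{Symmetric quasi-Banach function spaces}

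Throughout, $\F$ is $\mathbb R$ or $\mathbb C$, and $I=[0,\alpha)$ with $\alpha=1$ or $\alpha=\infty$. Lebesgue measure is denoted by $\mu$. For a measurable $f:I\to\F$ we put
\[
n_f(s):=\mu\{|f|>s\},\qquad s>0 .
\]

\begin{definition}
A nonzero quasi-Banach space $E$ of (classes of) measurable functions on $I$ is \emph{symmetric} if $f\in E$ and $n_g\le n_f$ imply $g\in E$ and $\|g\|_E\le\|f\|_E$.
\end{definition}

By the Aoki--Rolewicz theorem (see \cite{KPR}), there are $\sigma\in(0,1]$ and an equivalent quasi-norm on $E$ whose $\sigma$-th power is subadditive. We denote this power by $\nu$. Thus
\[
\nu(f+g)\le\nu(f)+\nu(g),\qquad \nu(\lambda f)=|\lambda|^\sigma\nu(f),
\]
and $\nu(f)$ is comparable to $\|f\|_E^\sigma$. For an operator $S$ on $E$ we set $\nu(S):=\sup\{\nu(Sf):\nu(f)\le1\}$. This quantity is subadditive and submultiplicative. The letter $C$ stands for constants depending only on $E$ and the choice of $\nu$.

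The following facts are standard. We include proofs, since we do not assume local convexity.

\begin{lemma}\label{lem:sym}
Let $E$ be a symmetric space and let $f\in E$.

(i) If $k\in\mathbb N$ and $n_g\le k\,n_f$, then $g\in E$ and $\nu(g)\le Ck\,\nu(f)$.

(ii) We have $\chi_B\in E$ whenever $\mu(B)<\infty$, and
\[
\min\{1,n_f(s)\}\le Cs^{-\sigma}\nu(f),\qquad s>0 .
\]
In particular, convergence in $E$ implies convergence in measure.

(iii) If $E$ is separable, $|f_j|\le|f|$ and $f_j\to0$ a.e., then $\nu(f_j)\to0$. In particular, $\nu(\chi_B)\to0$ as $\mu(B)\to0$.
\end{lemma}

\begin{proof}
(i) Round each nonzero value of $|g|$ down to an integer power of $2$, obtaining $h$ with $h\le|g|\le2h$. Cut each level set of $h$ into $k$ parts of equal measure. This writes $h$ as a sum of $k$ functions with distribution function $n_h/k\le n_f$, and (i) follows.

(ii) Since $E\ne\{0\}$, it contains the indicator of some set of finite positive measure, and then of all such sets by (i). Suppose that $\beta:=\min\{1,n_f(s)\}>0$, and take $B\subset\{|f|>s\}$ of measure $\beta$. By (i),
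\[
\nu(\chi_{[0,1)})\le C\beta^{-1}\nu(\chi_B)\le C\beta^{-1}s^{-\sigma}\nu(f).
\]

(iii) Let the sets $B_j$ decrease to a null set. We claim that $\nu(f\chi_{B_j})\to0$. Otherwise $(f\chi_{B_j})$ is not a Cauchy sequence, because by (ii) its only possible limit is $0$. Hence there are disjoint sets $G_i$ with $\inf_i\|f\chi_{G_i}\|_E>0$. The functions $f\sum_{i\in J}\chi_{G_i}$, $J\subset\mathbb N$, then form an uncountable separated set, which is impossible.

Now fix $\eps>0$ and apply the claim to $B_j=\{\sup_{i\ge j}|f_i|>\eps|f|\}$. Since $|f_j|\le\eps|f|+|f|\chi_{B_j}$, we get $\nu(f_j)\to0$. The last assertion follows by comparing $\chi_B$ with $\chi_{[0,\mu(B))}$.
\end{proof}

\subsection{Grids and matrix operators}\label{sec:grids}

A \emph{grid} $\cD$ is a finite partition of an interval $\Omega=[0,s)$, $s<\alpha$, into half-open intervals, called \emph{cells}. An integer $\gamma$ is a \emph{bound} for $\cD$ if there are at most $\gamma$ cells and their lengths lie in $[\gamma^{-1},\gamma]$. We put $K=\F^{\cD}$ and identify operators on $K$ with matrices. For a vector or a matrix, $|\cdot|_\infty$ is the largest modulus of an entry.

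For a cell $\Delta$, let $\phi_\Delta:[0,1)\to\Delta$ be the increasing affine bijection. A function $f$ on $I$ determines the $K$-valued function
\[
\mathbf f(x):=\big(f(\phi_\Delta(x))\big)_{\Delta\in\cD},\qquad x\in[0,1).
\]
Let $A$ be a bounded measurable function on $[0,1)$ whose values are matrices on $K$. We define $\pi(A)f$ to be the function $g$ which vanishes outside $\Omega$ and satisfies
\[
\mathbf g(x)=A(x)\mathbf f(x).
\]
Restricted to constant matrices, $\pi$ is linear and multiplicative.

Let $L=\sup_x|A(x)|_\infty$. Then $|\pi(A)f|$ is at most $L$ times a sum of at most $\gamma^2$ functions, independent of $A$, whose distribution functions do not exceed $\gamma^2n_f$. By Lemma~\ref{lem:sym}(i),
\begin{equation}\label{eq:pi}
\nu(\pi(A))\le C\gamma^4L^\sigma .
\end{equation}
If $E$ is separable, the same domination and Lemma~\ref{lem:sym}(iii) show that, for uniformly bounded $A_j$ and $f\in E$,
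\begin{equation}\label{eq:dom}
A_j\to A\ \text{a.e.}\quad\Longrightarrow\quad \pi(A_j)f\to\pi(A)f\ \text{in }E .
\end{equation}

We pass from $\cD$ to a grid $\cD'$ on a longer interval $[0,s')$ in one of two ways. In both, $[s,s')$ is divided into some number $\ell$ of \emph{new cells} of equal length.

In an \emph{extension}, the cells of $\cD$ are kept. Then $K'=K\oplus\F^\ell$ and
\begin{equation}\label{eq:ext}
\pi(A)=\pi'(A\oplus0).
\end{equation}

In a \emph{splitting with ratio} $\theta\in(0,1)$, each cell $\Delta\in\cD$ is replaced by $\Delta^-=\phi_\Delta([0,\theta))$ and $\Delta^+=\phi_\Delta([\theta,1))$. Then $K'=K\oplus K\oplus\F^\ell$, and we write its vectors as $v=(v^-,v^+,v^0)$. We have
\begin{equation}\label{eq:split}
\pi(A)=\pi'(A^-\oplus A^+\oplus0),
\end{equation}
where $A^-(x)=A(\theta x)$ and $A^+(x)=A(\theta+(1-\theta)x)$.

\section{Auxiliary results}\label{sec:aux}

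In this section $K=\F^d$ with $d\ge2$. A matrix $Z$ on $K$ is a \emph{block} if $Z^d=0\ne Z^{d-1}$. It then has a \emph{cyclic vector} $e$, that is, $e,Ze,\dots,Z^{d-1}e$ is a basis. We put
\[
\cA(Z):=\operatorname{span}\{Z,Z^2,\dots,Z^{d-1}\}.
\]
Every element of $\cA(Z)$ equals $a(Z)$ for a unique polynomial $a$ with $a(0)=0$ and $\deg a<d$. It is a block if and only if $a'(0)\ne0$, and in that case $\cA(a(Z))=\cA(Z)$.

\subsection{Separation of two copies of a block}

The next lemma is a version of the basic step of \cite{Cl}; compare \cite[Lemma~4.2]{MG} and \cite[Proposition~3.1]{BCNR}. In this version the dimension stays fixed while the error tends to zero.

\begin{lemma}\label{lem:sep}
Let $Z$ be a block on $K$, and let $K'=K\oplus K\oplus\F^{d(d-1)}$. There are blocks $Z_\eta$ on $K'$ and maps $\Sigma_\eta:\cA(Z)\times\cA(Z)\to\cA(Z_\eta)$, $\eta>0$, with the following properties.

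(a) $\Sigma_\eta(A,B)\to A\oplus B\oplus0$ as $\eta\to0$, for all $A,B\in\cA(Z)$.

(b) If $t\in\cA(Z)$ is a block, then so is $\Sigma_\eta(t,t)$.

(c) If $v\in K'$, $v^-\ne0$ and $w\in K$, then $Av=(0,w,0)$ for some $A\in\cA(Z_\eta)$.
\end{lemma}

\begin{proof}
Put $b=d+1$ and $Q=db=\dim K'$, and let $e$ be cyclic for $Z$. Define a basis $g_1,\dots,g_Q$ of $K'$ by
\[
g_i=(Z^{i-1}e,0,0),\qquad g_{ib}=(0,Z^{i-1}e,0),\qquad 1\le i\le d,
\]
taking for the remaining $g_j$ the unit vectors of the third summand. Set
\[
\psi(j)=\begin{cases}0,& j\le d,\\ Qj,& b\mid j,\\ (Q+1)j,&\text{otherwise},\end{cases}
\]
and define $Z_\eta g_j=\eta^{\psi(j+1)-\psi(j)}g_{j+1}$ for $j<Q$, and $Z_\eta g_Q=0$. This is a block.

The exponent $\psi(j+1)-\psi(j)$ is $0$ for $j<d$. For $d\le j<Q$ it is at least $Q(j+1)-(Q+1)j=Q-j>0$. Hence $Z_\eta\to Z\oplus0\oplus0$.

For $j\le Q-b$, the difference $\psi(j+b)-\psi(j)$ equals $Qb$ if $b\mid j$, and is at least $(Q+1)b$ otherwise. Hence
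\[
Y_\eta:=\eta^{-Qb}Z_\eta^{\,b}\to0\oplus Z\oplus0 .
\]
For polynomials $a_1,a_2$ of degree less than $d$ that vanish at $0$, put
\begin{equation}\label{eq:Sigma}
\Sigma_\eta(a_1(Z),a_2(Z)):=a_1(Z_\eta)+a_2(Y_\eta).
\end{equation}
Then (a) holds. The coefficient of the first power of $Z_\eta$ in \eqref{eq:Sigma} is $a_1'(0)$, which gives (b).

If $v^-\ne0$, the first nonzero coordinate of $v$ in the basis $(g_j)$ has an index $j\le d$. Consequently $\cA(Z_\eta)v=\operatorname{span}\{g_{j+1},\dots,g_Q\}$, and this subspace contains $0\oplus K\oplus0$.
\end{proof}

\begin{corollary}\label{cor:sep}
In the setting of Lemma~\ref{lem:sep}, let $t\in\cA(Z)$ be a block, let $\cF\subset\cA(Z)$ be finite, let $\cQ$ be a finite set of polynomials vanishing at $0$, and let $\eps>0$. Then there are $\eta>0$ and a finite set $\cF'\subset\cA(Z_\eta)$ containing $0$ such that:

(i) the block $t'=\Sigma_\eta(t,t)$ satisfies $|q(t')-q(t)\oplus q(t)\oplus0|_\infty\le\eps$ for all $q\in\cQ$;

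(ii) for all $A,B\in\cF$, some $A'\in\cF'$ satisfies $|A'-A\oplus B\oplus0|_\infty\le\eps$;

(iii) if $v\in K'$, $w\in K$, $|v|_\infty,|w|_\infty\le1/\eps$ and $|v^-|_\infty\ge\eps$, then some $A'\in\cF'$ satisfies $|A'v-(0,w,0)|_\infty\le\eps$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:sep}(a), for small $\eta$ condition (i) holds and the matrices $\Sigma_\eta(A,B)$ satisfy (ii). Fix such an $\eta$. The pairs $(v,w)$ in (iii) form a compact set. By Lemma~\ref{lem:sep}(c), it is covered by the open sets
\[
\{(v,w):\ |A'v-(0,w,0)|_\infty<\eps\},\qquad A'\in\cA(Z_\eta).
\]
Let $\cF'$ consist of $0$, the matrices $\Sigma_\eta(A,B)$ with $A,B\in\cF$, and the matrices of a finite subcover.
\end{proof}

\subsection{Replacing a polynomial by a power}

The basis in the next proof is adapted from the row grids of \cite[Sections~2 and~3]{BCNR}. We let the scales decrease from each row to the next. This makes the long power almost vanish on the added coordinates, with an error that is exponentially small in the dimension.

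\begin{lemma}\label{lem:conv}
Let $t$ be a block on $K$, let $A\in\cA(t)$ and let $\varrho>1$. For every integer $c>2d$ there are a block $S_c$ on $K\oplus\F^{d(c-1)}$ and a matrix $U_c$ on $\F^{d(c-1)}$ with the following properties.

(a) Each row and each column of $U_c$ has at most one nonzero entry, and $|U_c|_\infty\le\varrho$.

(b) For every polynomial $q$ with $q(0)=0$ there is $L$, independent of $c$, such that
\[
|q(S_c)-q(t)\oplus q(U_c)|_\infty+|q(S_c^{\,c})-q(A)\oplus0|_\infty\le L\,c\,\varrho^{-c/(2d)} .
\]
\end{lemma}

\begin{proof}
Write $A=a(t)$ with $a(0)=0$ and $\deg a<d$, and put $u=\varrho^{-c/(2d)}<1$. We work in the ring $R=\F[z]/(z^{cd})$ and write $y=z^c$. The monomials $z^iy^r$, $0\le i<c$, $0\le r<d$, form a basis of $R$. For the same indices set
\[
h_{i,r}=\begin{cases}
z^i,& r=0,\ i<d,\\
u^{-r}z^iy^{r-1}(y-a(z)),& r\ge1,\ i+r<d,\\
u^{-d-r}\varrho^{-i}z^iy^r,& i+r\ge d.
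\end{cases}
\]
Modulo monomials with smaller $r$, the element $h_{i,r}$ is a nonzero multiple of $z^iy^r$. Hence these elements also form a basis.

Let $e$ be cyclic for $t$. Identify $R$ with $K\oplus\F^{d(c-1)}$ by sending $h_{i,0}$, $i<d$, to $t^ie$, and the other $h_{i,r}$ to the unit vectors of the second summand. Let $S_c$ be multiplication by $z$. It is a block, and $S_c^{\,c}$ is multiplication by $y$.

Below, $O(u^k)$ denotes an element of $R$ whose coordinates in the basis $(h_{i,r})$ are bounded by $u^k$ times a constant independent of $c$. Since $y^d=0$, the definition gives
\begin{equation}\label{eq:c1}
z^iy^r=O(u^{d+r})\qquad(i\le2d,\ r\le d,\ i+r\ge d).
\end{equation}
As $a(0)=0$, it follows that
\begin{equation}\label{eq:c2}
z^{d-r}y^{r-1}(y-a(z))=O(u^{d+r-1})\qquad(1\le r\le d).
\end{equation}
Moreover,
\begin{equation}\label{eq:c3}
z^iy^r=O(1)\qquad(i\le2d,\ r\le d).
\end{equation}
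Indeed, by \eqref{eq:c1} only the case $r\ge1$, $i+r<d$ needs checking. It follows by induction on $r$ from the identity $z^iy^r=u^rh_{i,r}+a(z)z^iy^{r-1}$.

We now multiply the three kinds of basis vectors by $z$ and by $y$.

Let $r=0$ and $i<d$. By \eqref{eq:c1}, $zh_{i,0}=t(t^ie)+O(u)$ and $a(z)z^i=A(t^ie)+O(u)$. The element $z^i(y-a(z))$ equals $uh_{i,1}$ if $i<d-1$, and is $O(u^d)$ by \eqref{eq:c2} if $i=d-1$. Thus $yh_{i,0}=A(t^ie)+O(u)$.

Let $r\ge1$ and $i+r<d$. If $i+r<d-1$, then $zh_{i,r}=h_{i+1,r}$ and $yh_{i,r}=uh_{i,r+1}$. If $i+r=d-1$, then \eqref{eq:c2} gives $zh_{i,r}=O(u^{d-1})$ and $yh_{i,r}=O(u^d)$. Both are $O(u)$, since $d\ge2$.

Let $i+r\ge d$. Then $yh_{i,r}$ equals $uh_{i,r+1}$, or $0$ if $r=d-1$. If $i<c-1$, then $zh_{i,r}=\varrho h_{i+1,r}$. Finally, by \eqref{eq:c3} and $\varrho^{-c}=u^{2d}$,
\[
zh_{c-1,r}=\varrho\,u^{d-r}y^{r+1}=O(u).
\]

Define $U_c$ by $U_ch_{i,r}=h_{i+1,r}$ if $r\ge1$ and $i+r<d-1$, by $U_ch_{i,r}=\varrho h_{i+1,r}$ if $i+r\ge d$ and $i<c-1$, and as $0$ on the other unit vectors. Then (a) holds. We have shown that all entries of $S_c-t\oplus U_c$ and of $S_c^{\,c}-A\oplus0$ are bounded by a constant times $u$; the change from the basis $(t^ie)$ to the standard basis of $K$ does not depend on $c$.

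Hence the norms of these two matrices, as operators on $\ell^\infty_{cd}$, are bounded by a constant times $cu$. The norms of $t\oplus U_c$ and $A\oplus0$, and the numbers $cu$, are bounded in $c$. A polynomial is Lipschitz on each ball of a normed algebra, with a constant depending only on the polynomial and the radius. This proves (b).
\end{proof}

\section{A density criterion}\label{sec:dens}

Fix numbers $0<s_0<s_1<\cdots$ increasing to $\alpha$, and put $\Omega_m=[0,s_m)$. We consider grids $\cD_m$ on $\Omega_m$, $m\ge0$, in which $\cD_m$ arises from $\cD_{m-1}$ by an extension or a splitting, called \emph{step $m$}. We write $K_m$ and $\pi_m$ for the objects attached to $\cD_m$ in Section~\ref{sec:grids}. Let $\gamma_m$ be the least bound for $\cD_m$ with $\gamma_m\ge2^m$, and set
\[
\eps_m:=\gamma_m^{-m}.
\]
These numbers do not depend on $E$. For every symmetric space $E$ we have $\gamma_m^4\eps_m^\sigma\le2^{-m}$ as soon as $m\sigma\ge5$, and therefore
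\begin{equation}\label{eq:delta}
\delta_N:=\sum_{m>N}\gamma_m^4\eps_m^\sigma\to0\qquad(N\to\infty).
\end{equation}

\begin{definition}\label{def:tower}
A \emph{tower} is a sequence of grids as above, together with finite sets $\cF_m$ of matrices on $K_m$, each containing $0$, that satisfy the following conditions.

(T1) If step $m$ is an extension, then to each $A\in\cF_{m-1}$ there is assigned $[A]\in\cF_m$ with $|[A]-A\oplus0|_\infty\le\eps_m$.

(T2) If step $m$ is a splitting, then to each pair $A,B\in\cF_{m-1}$ there is assigned $[A;B]\in\cF_m$ with $|[A;B]-A\oplus B\oplus0|_\infty\le\eps_m$.

(T3) If step $m$ is a splitting, $v\in K_m$, $w\in K_{m-1}$, $|v|_\infty,|w|_\infty\le1/\eps_m$ and $|v^-|_\infty\ge\eps_m$, then $|Av-(0,w,0)|_\infty\le\eps_m$ for some $A\in\cF_m$.

(T4) Each ratio $1/j$, $j=2,3,\dots$, is used in infinitely many splittings.
\end{definition}

\begin{theorem}\label{th:dens}
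Let a tower be given, let $E$ be a separable symmetric space, and let $f\in E$, $f\ne0$. Then, for every $N_0$, the set
\[
\{\pi_N(B)f:\ N\ge N_0,\ B\in\cF_N\}
\]
is dense in $E$.
\end{theorem}

We deduce this from two lemmas. The first reaches the target with a matrix that varies from point to point. The second replaces that variable matrix by a constant one at a later level.

By (T4), the ratio $1/2$ is used infinitely often. Hence the lengths of the cells of $\cD_m$ contained in a fixed $\Omega_l$ tend to zero uniformly as $m\to\infty$. Call $g$ a \emph{step function} if, for some $l$, it is constant on the cells of $\cD_l$ and vanishes outside $\Omega_l$. A bounded function supported in $\Omega_l$ is the bounded a.e. limit of its averages over the cells of $\cD_m$. Two applications of Lemma~\ref{lem:sym}(iii) therefore show that step functions are dense in $E$.

\begin{lemma}\label{lem:reach}
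Under the assumptions of Theorem~\ref{th:dens}, let $g$ be a step function and $\eps>0$. Then for infinitely many $n$ there is a measurable $A:[0,1)\to\cF_n$ with $\nu(\pi_n(A)f-g)<\eps$.
\end{lemma}

\begin{proof}
Let $g$ be a step function for the grid $\cD_l$. By Lemma~\ref{lem:sym}(iii), there is an integer $j\ge4$ such that
\begin{equation}\label{eq:j}
\nu(g\chi_B)<\eps/2\quad\text{whenever }\mu(B)\le3s_l/j .
\end{equation}
Choose $\beta>0$ for which $G=\{|f|\ge\beta\}$ has positive measure. We consider those $n>l$ for which step $n$ is a splitting with ratio $1/j$, and show that all sufficiently large ones will do. Let $\mathbf f$ be the vector function of $f$ with respect to $\cD_n$.

Let $\Delta\in\cD_{n-1}$ be the cell containing a fixed density point of $G$. For large $n$ we have $\eps_n\le\beta$ and
\[
\mu(\Delta\setminus G)\le\mu(\Delta)/j^2=\mu(\Delta^-)/j .
\]
Since $f\circ\phi_{\Delta^-}$ is a coordinate of $\mathbf f^-$, we get
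\[
\mu\{x:\ |\mathbf f(x)^-|_\infty<\eps_n\}\le1/j .
\]
All cells of $\cD_n$ have length at least $1/\gamma_n$. So Lemma~\ref{lem:sym}(ii) gives, for large $n$,
\[
\mu\{x:\ |\mathbf f(x)|_\infty>1/\eps_n\}\le\gamma_n\,n_f(1/\eps_n)\le C\gamma_n\eps_n^\sigma\nu(f)\le1/j .
\]
Let $X\subset[0,1)$ be the complement of the union of these two sets. Then $\mu(X)\ge1-2/j$.

Let $w\in K_{n-1}$ be the vector of values of $g$. For large $n$ we have $|w|_\infty\le1/\eps_n$. Enumerate $\cF_n$. For $x\in X$, let $A(x)$ be the first element of $\cF_n$ with
\[
|A(x)\mathbf f(x)-(0,w,0)|_\infty\le\eps_n ,
\]
which exists by (T3). For $x\notin X$ put $A(x)=0$. Then $A$ is measurable and
\[
|\pi_n(A)f-g\chi_Y|\le\eps_n\chi_{\Omega_n},\qquad\text{where }Y=\bigcup_{\Delta\in\cD_{n-1}}\phi_{\Delta^+}(X).
\]
The set $Y$ occupies a proportion at least $(1-1/j)(1-2/j)\ge1-3/j$ of each cell of $\cD_{n-1}$. Hence $\mu(\Omega_l\setminus Y)\le3s_l/j$, and $\nu(g-g\chi_Y)<\eps/2$ by \eqref{eq:j}. Finally, $\mu(\Omega_n)\le\gamma_n^2$, so that
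\[
\nu(\pi_n(A)f-g\chi_Y)\le C\gamma_n^2\eps_n^\sigma<\eps/2
\]
for large $n$.
\end{proof}

For $n\le N$, the grid $\cD_N$ subdivides all cells of $\cD_n$ in the same proportions. Thus there is a partition $\cP_{n,N}$ of $[0,1)$ into intervals such that the cells of $\cD_N$ inside any $\Delta\in\cD_n$ are the intervals $\phi_\Delta(J)$, $J\in\cP_{n,N}$. For fixed $n$, the mesh of $\cP_{n,N}$ tends to $0$ as $N\to\infty$.

\begin{lemma}\label{lem:loc}
If $A:[0,1)\to\cF_n$ is constant on the intervals of $\cP_{n,N}$, then there is $B\in\cF_N$ with $\nu(\pi_N(B)-\pi_n(A))\le C\delta_n$.
\end{lemma}

\begin{proof}
Put $A_n=A$. For $n<m\le N$ define $A_m:[0,1)\to\cF_m$ as follows. If step $m$ is an extension, let $A_m(x)=[A_{m-1}(x)]$. If it is a splitting with ratio $\theta$, let
\[
A_m(x)=\big[A_{m-1}(\theta x);\,A_{m-1}(\theta+(1-\theta)x)\big].
\]
In the first case $\cP_{m-1,N}=\cP_{m,N}$. In the second, $\cP_{m-1,N}$ consists of the images of the intervals of $\cP_{m,N}$ under $x\mapsto\theta x$ and $x\mapsto\theta+(1-\theta)x$. By induction, $A_m$ is constant on the intervals of $\cP_{m,N}$. In particular, $A_N$ is a constant $B\in\cF_N$.

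By \eqref{eq:ext}, \eqref{eq:split}, (T1), (T2) and \eqref{eq:pi},
\begin{equation}\label{eq:onestep}
\nu\big(\pi_m(A_m)-\pi_{m-1}(A_{m-1})\big)\le C\gamma_m^4\eps_m^\sigma .
\end{equation}
Summing over $m$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:dens}]
Let $g$ be a step function and $\eps>0$. Take $n\ge N_0$ and $A$ as in Lemma~\ref{lem:reach}, with $n$ so large that $C\delta_n\nu(f)<\eps$ for the constant $C$ of Lemma~\ref{lem:loc}.

For $N\ge n$, define $\widetilde A_N$ on each $J\in\cP_{n,N}$ to be a value which $A$ takes on a subset of $J$ of largest measure. If $x$ is a density point of the level set of $A$ that contains it, then $\widetilde A_N(x)=A(x)$ for all large $N$. So $\widetilde A_N\to A$ a.e. Since $\cF_n$ is finite, \eqref{eq:dom} provides an $N$ with
\[
\nu\big(\pi_n(\widetilde A_N)f-\pi_n(A)f\big)<\eps .
\]
Lemma~\ref{lem:loc}, applied to $\widetilde A_N$, now gives $B\in\cF_N$ with $\nu(\pi_N(B)f-g)<3\eps$.
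\end{proof}

\section{An operator without nontrivial closed invariant subsets}\label{sec:main}

\begin{theorem}\label{th:main}
There are linear operators $T_m$, $m\ge0$, on the space of measurable functions on $I$ with the following property. In every separable symmetric quasi-Banach space $E$ on $I$ they converge strongly to a bounded operator $T$, and the orbit $\{T^kf:k\ge0\}$ of every nonzero $f\in E$ is dense in $E$.
\end{theorem}

By Lemma~\ref{lem:sym}(ii), $Tf$ is the limit of $T_mf$ in measure, so it does not depend on the space $E$ containing $f$. We record two consequences before giving the proof.

\begin{corollary}\label{cor:Lp}
For every $0<p<\infty$, and in particular for $0<p<1$, the operator $T$ is bounded on $L^p(I)$, and its only nonempty closed invariant subsets there are $\{0\}$ and $L^p(I)$. The same is true in the Lorentz spaces $L^{p,q}(I)$, $0<p,q<\infty$, and in all separable quasi-Banach Orlicz spaces on $I$.
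\end{corollary}

\begin{corollary}\label{cor:inter}
Let $E_1,E_2,\dots$ be separable symmetric spaces on $I$, and give $F=\bigcap_jE_j$ the topology defined by all their quasi-norms. Then $T$ is continuous on $F$, and every nonzero element of $F$ has a dense orbit. This applies, for example, to $\bigcap_{0<p<q}L^p[0,1)$, where $0<q\le\infty$.
\end{corollary}

\begin{proof}
Each finite intersection $E_1\cap\dots\cap E_j$, with the maximum of the quasi-norms, is a separable symmetric space. The traces on $F$ of the balls of these spaces form a base of the topology of $F$, so Theorem~\ref{th:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Fix a sequence $(\theta_i)_{i\ge1}$ of numbers of the form $1/j$, $j\ge2$, in which each of them occurs infinitely often. We construct a tower, blocks $t_m$ on $K_m$ with $\cF_m\subset\cA(t_m)$, and integers $1=k_0\le k_1\le\cdots$. No function space is involved in these choices.

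As the construction proceeds, each $B\in\cF_N$ acquires \emph{descendants} $B^{(m)}\in\cF_m$, $m\ge N$. They are defined by $B^{(N)}=B$ and
\[
B^{(m)}=[B^{(m-1)}]\qquad\text{or}\qquad B^{(m)}=[B^{(m-1)};B^{(m-1)}],
\]
according as step $m$ is an extension or a splitting. We enumerate each $\cF_N$ when it is created. We also assign in advance to each even $m\ge2$ a pair of integers $(N,i)$, $N\ge0$, $i\ge1$, so that every pair is assigned infinitely often.

Let $\cD_0$ have two cells, let $t_0$ be a nilpotent Jordan matrix of order two, and let $\cF_0=\{0\}$. Suppose that level $m-1$ has been constructed, and put $d=\dim K_{m-1}$.

\emph{Odd $m$.} Split $\cD_{m-1}$ with ratio $\theta_{(m+1)/2}$, adding $d(d-1)$ new cells. This determines $\eps_m$. Apply Corollary~\ref{cor:sep} with
\[
Z=t=t_{m-1},\quad \cF=\cF_{m-1},\quad \cQ=\{z^k:1\le k\le k_{m-1}\},\quad \eps=\eps_m .
\]
Put $t_m=t'$, $\cF_m=\cF'$ and $k_m=k_{m-1}$. Then $\cF_m\subset\cA(Z_\eta)=\cA(t_m)$, conditions (T2) and (T3) hold, and
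\begin{equation}\label{eq:odd}
|t_m^k-t_{m-1}^k\oplus t_{m-1}^k\oplus0|_\infty\le\eps_m\qquad(1\le k\le k_{m-1}).
\end{equation}

\emph{Even $m$.} Let $(N,i)$ be the pair assigned to $m$. If $N<m$ and $\cF_N$ has an $i$-th element $B$, put $B_m=B^{(m-1)}$; otherwise put $B_m=0$. Adding a small multiple of $t_{m-1}$ if necessary, we find a block $A_m\in\cA(t_{m-1})$ with
\begin{equation}\label{eq:target}
|A_m-B_m|_\infty\le\eps_{m-1}.
\end{equation}
Since $\cA(A_m)=\cA(t_{m-1})$, each $D\in\cF_{m-1}$ has the form $q_D(A_m)$ for a polynomial $q_D$ vanishing at $0$.

Apply Lemma~\ref{lem:conv} with $t=t_{m-1}$, $A=A_m$ and $\varrho=2^{1/k_{m-1}}$, and extend $\cD_{m-1}$ by $d(c-1)$ new cells. As $c\to\infty$ the resulting bound $\gamma_m$ is $O(c)$, so $1/\eps_m=O(c^m)$. The errors in Lemma~\ref{lem:conv}(b), on the other hand, decay exponentially in $c$. We can therefore fix $c>k_{m-1}$ so large that, with $t_m=S_c$, $U^{(m)}=U_c$ and $k_m=c$,
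\begin{gather}
|t_m^k-t_{m-1}^k\oplus(U^{(m)})^k|_\infty\le\eps_m\qquad(1\le k\le k_{m-1}),\label{eq:even}\\
|t_m^{k_m}-A_m\oplus0|_\infty\le\eps_m,\label{eq:power}\\
|q_D(t_m^{k_m})-D\oplus0|_\infty\le\eps_m\qquad(D\in\cF_{m-1}).\notag
\end{gather}
Let $\cF_m$ consist of $0$ and the matrices $[D]:=q_D(t_m^{k_m})$. Then $\cF_m\subset\cA(t_m)$ and (T1) holds.

This completes the construction, and (T4) holds by the choice of $(\theta_i)$. We set $T_m=\pi_m(t_m)$.

\emph{Convergence.} Let $E$ be a separable symmetric space and $f\in E$. Put $W_m=\pi_m(0\oplus U^{(m)})$ for even $m$, and $W_m=0$ for odd $m$. From \eqref{eq:odd} and \eqref{eq:even}, together with \eqref{eq:pi}, \eqref{eq:ext} and \eqref{eq:split}, we obtain
\begin{equation}\label{eq:incr}
\nu(T_m^k-T_{m-1}^k-W_m^k)\le C\gamma_m^4\eps_m^\sigma\qquad(1\le k\le k_{m-1}).
\end{equation}
The new cells of step $m$ have equal lengths. By Lemma~\ref{lem:conv}(a), for $1\le k\le k_{m-1}$ the operator $W_m^k$ translates the restrictions of $f$ to some of these cells onto distinct new cells, and multiplies them by scalars of modulus at most $\varrho^k\le2$. The sets $\Omega_m\setminus\Omega_{m-1}$ are disjoint. Hence, for $M>N$ and $1\le k\le k_N$, the distribution function of $\sum_{m=N+1}^MW_m^kf$ does not exceed that of $2f\chi_{I\setminus\Omega_N}$. Summing \eqref{eq:incr}, we get
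\begin{equation}\label{eq:tail}
\nu(T_M^kf-T_N^kf)\le C\delta_N\nu(f)+C\nu(f\chi_{I\setminus\Omega_N})\qquad(1\le k\le k_N).
\end{equation}
The right-hand side tends to $0$ as $N\to\infty$, by \eqref{eq:delta} and Lemma~\ref{lem:sym}(iii).

The case $k=1$ shows that the $T_m$ are uniformly bounded on $E$ and converge strongly to a bounded operator $T$. Consequently $T_M^k\to T^k$ strongly for each $k$. Letting $M\to\infty$ in \eqref{eq:tail} with $k=k_N$ yields
\begin{equation}\label{eq:diag}
\nu\big(T^{k_N}f-T_N^{k_N}f\big)\to0\qquad(N\to\infty).
\end{equation}

\emph{Density of orbits.} Let $f\ne0$ and $B\in\cF_N$. Inequality \eqref{eq:onestep}, applied to constant matrix functions, gives
\[
\nu\big(\pi_{m-1}(B^{(m-1)})-\pi_N(B)\big)\le C\delta_N\qquad(m>N).
\]
There are infinitely many even $m$ with $B_m=B^{(m-1)}$. For these, \eqref{eq:target} and \eqref{eq:power} imply
\[
\nu\big(T_m^{k_m}-\pi_N(B)\big)\le C\delta_N+C\delta_{m-2}.
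\]
Combining this with \eqref{eq:diag}, we conclude that
\[
\inf_k\nu\big(T^kf-\pi_N(B)f\big)\le C\delta_N\nu(f).
\]
By Theorem~\ref{th:dens}, the functions $\pi_N(B)f$ with $N\ge N_0$ are dense in $E$. Hence, for every $g\in E$ and every $N_0$,
\[
\inf_k\nu(T^kf-g)\le C\delta_{N_0}\nu(f).
\]
Letting $N_0\to\infty$ shows that $g$ lies in the closure of the orbit of $f$.
\end{proof}

\begin{remark}
In contrast with Read's theorem for Banach spaces, the existence of such an operator does not pass from a complemented subspace to a separable quasi-Banach space containing it. Every operator on $L^{1/2}\oplus\ell^1$ leaves the first summand invariant, since that summand is the common kernel of all continuous functionals. Yet each summand carries an operator without nontrivial closed invariant subsets.
\end{remark}

\section{A positive quasinilpotent operator without nontrivial closed invariant subspaces}\label{sec:pos}

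A positive operator leaves the positive cone invariant, and the orbits of a quasinilpotent operator tend to zero. So the operator of Theorem~\ref{th:main} has neither property. If one only asks for the absence of invariant subspaces, both can be had at once, and Lemma~\ref{lem:conv} is not needed. For $E=L^2[0,1]$ the following result is due to Tradacete \cite{Tr}.

\begin{theorem}\label{th:pos}
There are positive linear operators $V_m$, $m\ge0$, on the space of measurable functions on $I$ with the following property. In every separable symmetric quasi-Banach space $E$ on $I$ they converge in the operator quasi-norm to a positive operator $V$ such that $\|V^k\|^{1/k}\to0$ and the only closed $V$-invariant subspaces are $\{0\}$ and $E$.
\end{theorem}

\begin{proof}
We build a tower in which every step is a splitting, step $m$ having the ratio $\theta_m$ fixed in Section~\ref{sec:main}. Start with the same $\cD_0$, $t_0$ and $\cF_0$ as there, and put $Z_0=t_0$ and $\cQ_0=\{z\}$. Write $d_m=\dim K_m$.

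At step $m$, add $d_{m-1}(d_{m-1}-1)$ new cells and apply Corollary~\ref{cor:sep} to $Z_{m-1}$, $t_{m-1}$, $\cF_{m-1}$, $\cQ_{m-1}$ and $\eps_m$. Put $Z_m=Z_\eta$, $t_m=t'$ and $\cF_m=\cF'$. Since $\cA(t_m)=\cA(Z_m)$, each $B\in\cF_m$ equals $q_B(t_m)$ for a polynomial $q_B$ vanishing at $0$. Set
\[
\cQ_m=\cQ_{m-1}\cup\{(mz)^{d_m}\}\cup\{q_B:\ B\in\cF_m\}.
\]

We check that each $t_m$ can be taken to have nonnegative entries. Suppose that, in some ordering of the unit vectors, $Z_{m-1}$ is a weighted shift with positive weights, and that $t_{m-1}$ is a polynomial in $Z_{m-1}$ with nonnegative coefficients. This holds for $m=1$. In the proof of Lemma~\ref{lem:sep}, take for $e$ the first unit vector in that ordering. Then all $g_j$ are positive multiples of unit vectors, so $Z_m$ is again a weighted shift with positive weights. By \eqref{eq:Sigma}, $t_m$ is a polynomial in $Z_m$ with nonnegative coefficients. Thus the operators $V_m=\pi_m(t_m)$ are positive.

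Let $E$ be a separable symmetric space. By Corollary~\ref{cor:sep}(i), \eqref{eq:split} and \eqref{eq:pi},
\[
\nu\big(q(V_m)-q(V_{m-1})\big)\le C\gamma_m^4\eps_m^\sigma\qquad(q\in\cQ_{m-1}).
\]
Taking $q=z$, we see that the $V_m$ converge in the operator quasi-norm to an operator $V$, which is positive by Lemma~\ref{lem:sym}(ii). Summing over $m>N$ gives
\begin{equation}\label{eq:V}
\nu\big(q(V)-\pi_N(q(t_N))\big)\le C\delta_N\qquad(q\in\cQ_N).
\end{equation}

Since $t_N^{d_N}=0$, the choice $q=(Nz)^{d_N}$ yields $\nu(V^{d_N})\le C\delta_NN^{-\sigma d_N}$. Therefore $\inf_k\nu(V^k)^{1/k}=0$, and submultiplicativity gives $\nu(V^k)^{1/k}\to0$.

Finally, let $M$ be a closed $V$-invariant subspace containing some $f\ne0$. For $B\in\cF_N$, $N\ge1$, we have $q_B(V)f\in M$, and by \eqref{eq:V}
\[
\nu\big(q_B(V)f-\pi_N(B)f\big)\le C\delta_N\nu(f).
\]
Theorem~\ref{th:dens} and \eqref{eq:delta} now show that $M=E$.
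\end{proof}

\begin{remark}
The endpoint $p=0$ is not covered by these results. Our estimates depend on the factor $L^\sigma$ in \eqref{eq:pi}, which has no analogue in the space of all measurable functions with the topology of convergence in measure. We do not know whether every continuous operator on that space has a nontrivial closed invariant subspace.
\end{remark}

\end{document}
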